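\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{enumitem}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lem}[Theorem]{Lemma}
\newtheorem{Prop}[Theorem]{Proposition}
\newtheorem{Cor}[Theorem]{Corollary}
\newtheorem{Not}[Theorem]{Notation}
\theoremstyle{definition}
\newtheorem{Def}[Theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{Rem}{Remark}

\newlist{thmenum}{enumerate}{1}
\setlist[thmenum]{label={\rm (\arabic*)}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\newcommand{\htr}{\widehat{\operatorname{tr}}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\hP}{\widehat{\mathcal{P}}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\G}{\mathbb{G}}

\title{The number of intermediate subalgebras of a finite index C$^*$-algebra inclusion}
\author{Claude}
\date{Autonomous unpublished manuscript}

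\begin{document}
\maketitle

\begin{abstract}
\noindent Given an irreducible inclusion of unital C$^*$-algebras with finite index $n$, we show that at most $2^{10}n^{\frac14\log_2n+2}$ intermediate subalgebras admit a conditional expectation. For factors and for simple C$^*$-algebras, this accounts for all intermediate subalgebras. Earlier general bounds were exponential in $n$, and the present one is optimal up to a factor of order $n^2$. We deduce bounds for Wassermann-type inclusions, and for the coideals and automorphisms of a finite quantum group. The proof rests on a sequence of isometries which approximately duplicate the Jones projections of all intermediate subalgebras at once.
\end{abstract}

\emph{Keywords}: Watatani index; intermediate subfactors; compact quantum groups; coideals

AMS 2020 \emph{Mathematics Subject Classification}: 46L37, 46L05, 46L67, 16T05

\section{Introduction}

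An inclusion of operator algebras with finite index, in the sense of V.~Jones~\cite{Jon} and Y.~Watatani~\cite{Wat1}, can be regarded as a quantum version of a finite group. Such inclusions are plentiful. For instance, K.~De~Commer and M.~Yamashita~\cite{DY} obtain one from any free action of a compact quantum group together with a finite dimensional representation. In this analogy the index is the order of the group and, by the Galois correspondence, the intermediate subalgebras are its subgroups. A basic problem is to find how many of them there can be.

We call a unital inclusion of C$^*$-algebras $B\subseteq A$ \emph{irreducible} if $B'\cap A=\mathbb{C}1$. We write $\cI=\cI(B\subseteq A)$ for the set of intermediate C$^*$-algebras which are the range of a conditional expectation on $A$. For an irreducible inclusion of finite index, $\cI$ contains every intermediate C$^*$-algebra when $A$ and $B$ are simple~\cite[Section 6]{Izu}, and every intermediate von Neumann algebra when $A$ and $B$ are factors~\cite{ILP}.

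The finiteness of $\cI$ was proved for factors by Watatani~\cite{Wat2} and by T.~Teruya and Watatani~\cite{TW}, and for simple C$^*$-algebras by S.~Ino and Watatani~\cite{IW}. For a subfactor of index $n$, R.~Longo~\cite{Lon2} gave the bound $(n^2)^{n^2}$ and asked whether it can be lowered to $n^n$. This was confirmed by K.C.~Bakshi, S.~Das, Z.~Liu and Y.~Ren~\cite{BDLR}, who also obtained the bound $9^n$; see~\cite{BG} for the C$^*$-algebraic setting. Further bounds are proved and compared in the recent paper~\cite{AGP}. The best general estimate in terms of the index that we know of is the one recorded there, $2^{(0.802+o(1))n}$. A quasi-polynomial bound is given in~\cite{BDLR} under the assumption that the second relative commutant is abelian.

A group of order $n$, on the other hand, has at most $n^{(\frac14+o(1))\log_2n}$ subgroups~\cite{BPS,FS}. Our main result is that the same estimate, with the same constant $\frac14$, holds for all irreducible inclusions.

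\begin{Theorem}\label{ThmMain}
Let $B\subseteq A$ be an irreducible inclusion of unital C$^*$-algebras with finite index $n$. Then
\[
|\cI|\leq 2^{10}\,n^{\frac14\log_2n+2}.
\]
\end{Theorem}

If $B$ is the fixed point algebra of an outer action of $(\mathbb{Z}/2)^{2r}$ on a factor $A$, then $n=2^{2r}$, and the graphs of the endomorphisms of $(\mathbb{Z}/2)^r$ already give $2^{r^2}=n^{\frac14\log_2n}$ intermediate subfactors. The theorem is therefore optimal up to a factor of order $n^2$.

We derive Theorem~\ref{ThmMain} from a finer inequality, which involves the two indices of each intermediate subalgebra.

\begin{Theorem}\label{ThmSum}
In the situation of Theorem~\ref{ThmMain}, every integer $k\geq1$ satisfies
\[
\sum_{C\in\cI}\frac{1}{[C:B]^{k}}\Bigl(1-\frac{6\,[A:C]}{2^{k}}\Bigr)_+^2\leq1.
\]
\end{Theorem}

For a finite group $G$ this has a simple explanation. A random $k$-tuple in $G$ lies in a given subgroup $H$ with probability $[G:H]^{-k}$, and then most likely generates $H$ if $2^k$ is large compared with $|H|$. These events are disjoint for different $H$. For a general inclusion there are no elements to sample. The relative commutants are noncommutative, so their minimal projections form a continuum, and the Jones projections of different subalgebras need not commute.

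What does carry over is the ability to produce a new sample from $k$ old ones. We attach a unit vector $\xi_C$ to each $C\in\cI$, and construct isometries, independent of $C$, which send $\xi_C^{\otimes k}$ to $\xi_C^{\otimes(k+1)}$ up to an error that is summable in $k$. Since high tensor powers of different $\xi_C$ are almost orthogonal, about $\log_2[A:C]$ copies of $\xi_C$ are enough to identify $C$. This limits the number of possible $C$.

The same method gives a bound in which the index does not appear. Let $A_1$ denote the basic construction of $B\subseteq A$.

\begin{Theorem}\label{ThmDim}
In the situation of Theorem~\ref{ThmMain}, put $d=\dim(B'\cap A_1)$. Then $|\cI|\leq 8\,d^{\,5\log_2d+18}$.
\end{Theorem}

Finally we turn to quantum groups. A finite quantum group is known to have finitely many coideal subalgebras~\cite{BBS,EW} and finitely many automorphisms~\cite{Rad}. We show that these numbers obey essentially the same bounds as for groups.

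\begin{Theorem}\label{ThmQG}
\begin{thmenum}
\item Let a compact quantum group act ergodically on a finite dimensional C$^*$-algebra $D$ of quantum dimension $n$. Then $D$ has at most $2^{10}n^{\frac14\log_2n+2}$ invariant unital $^*$-subalgebras.
\item A Hopf C$^*$-algebra of finite dimension $n$ has at most $2^{10}n^{\frac14\log_2n+2}$ right coideal $^*$-subalgebras, and at most $16\,n^{\log_2n+4}$ Hopf $^*$-automorphisms.
\end{thmenum}
\end{Theorem}

Several ingredients have precedents. The projections attached to an intermediate subalgebra are those of D.~Bisch~\cite{Bis}, and for finite quantum groups the vectors $\xi_C$ are the pre-subgroups of S.~Baaj, \'E.~Blanchard and G.~Skandalis~\cite{BBS}. Lemma~\ref{LemHalf} is a noncommutative form of the second moment estimate of P.~Erd\H{o}s and A.~R\'enyi~\cite{ER} for random subproducts. Identifying a subgroup from a few copies of a quantum state is the idea behind the work of M.~Ettinger, P.~H{\o}yer and E.~Knill~\cite{EHK} on the hidden subgroup problem. Our isometries have the same shape as the cloning maps of R.~Werner~\cite{Wer}, and the passage from identification to counting is a standard one in quantum information theory, cf.~\cite{Nay}. We do not settle whether the number of \emph{minimal} intermediate subalgebras is polynomial in the index; see~\cite{GX,BDLR} for this question.

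Section~\ref{SecRel} collects what we need about relative commutants and the Fourier transform between them. The core of the argument is Section~\ref{SecDup}, where the duplicating isometries are constructed. The first three theorems are proved in Section~\ref{SecCount}. Section~\ref{SecQG} treats Wassermann-type inclusions and proves Theorem~\ref{ThmQG}.

\medskip
\emph{General notations}

Identity maps are written $\iota$, and $t_+=\max(t,0)$. Inner products are linear in the second variable. All subalgebras contain the unit. If $\tau$ is a faithful positive trace on a finite dimensional C$^*$-algebra $\cP$, then $L^2(\cP,\tau)$ is $\cP$ with the inner product $\tau(x^*y)$.

\section{Relative commutants of finite index inclusions and associated projections}\label{SecRel}

The material of this section is standard for factors and for simple C$^*$-algebras, cf.~\cite{Bis,BG}. We include short proofs because we assume only irreducibility.

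\subsection{The basic construction}

We fix an irreducible inclusion $B\subseteq A$ with a conditional expectation $E\colon A\to B$ of finite index. This means that there is a finite family $(v_i)$ in $A$, called a \emph{quasi-basis}, such that
\[
x=\sum_iv_iE(v_i^*x)=\sum_iE(xv_i)v_i^*,\qquad x\in A.
\]
The index $n=[A:B]=\sum_iv_iv_i^*$ is central in $A$, hence a scalar. Any $B$-bimodule map $F\colon A\to B$ equals $E(h\,\cdot\,)$ with $h=\sum_iF(v_i)v_i^*\in B'\cap A$. Thus $E$ is the only conditional expectation onto $B$.

We use the following facts from~\cite{Wat1}. The algebra $A$ is a Hilbert $B$-module for the inner product $E(x^*y)$. All right $B$-linear maps on $A$ are adjointable, and they form a C$^*$-algebra $A_1$ which contains $A$ as left multiplications. Write $e_B$ for $E$ regarded as a projection in $A_1$. Then $x\otimes y\mapsto xe_By$ is an isomorphism of the algebraic tensor product $A\otimes_BA$ onto $A_1$. The formula
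\[
E_1(xe_By)=n^{-1}xy
\]
defines a faithful conditional expectation $A_1\to A$, with quasi-basis $(\sqrt n\,v_ie_B)$ and index $n$.

An element of $A'\cap A_1$ is right multiplication by an element of $B'\cap A$, so $A\subseteq A_1$ is again irreducible. Repeating the construction gives $A_1\subseteq A_2$, a projection $e_A\in A_2$ and a conditional expectation $E_2\colon A_2\to A_1$. We put
\[
\cP=B'\cap A_1,\qquad \hP=A'\cap A_2.
\]
These are the algebras of $B$-bimodule maps on $A$ and of $A$-bimodule maps on $A_1$, respectively. They are finite dimensional~\cite[Proposition 2.7.3]{Wat1}. By irreducibility, $E_1$ and $E_2$ restrict to faithful states on $\cP$ and $\hP$, which we denote by $\tr$ and $\htr$.

\begin{Lem}\label{LemTrace}
\begin{thmenum}
\item For $b\in\cP$ we have $\sum_iv_ibv_i^*=n\tr(b)1$.
\item The states $\tr$ and $\htr$ are traces.
\end{thmenum}
\end{Lem}

\begin{proof}
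For $x\in A$ we have
\[
\sum_ixv_ibv_i^*=\sum_{i,j}v_jbE(v_j^*xv_i)v_i^*=\sum_jv_jbv_j^*x.
\]
So the sum in (1) lies in $A'\cap A_1=\mathbb{C}1$, and applying $E_1$ gives its value.

For (2), it suffices to treat $\tr$, since $\htr$ is the corresponding state for $A\subseteq A_1$. The conditional expectation $F=E\circ E_1$ has the quasi-basis $(u_r)=(\sqrt n\,v_ie_Bv_j)_{i,j}$, and (1) gives $\sum_ru_rbu_r^*=n^2\tr(b)1$ for $b\in\cP$. Put $\sigma(b)=\sum_rF(u_rb)u_r^*$. This is the unique element of $A_1$ with $F(\sigma(b)x)=F(xb)$ for all $x\in A_1$, and it follows that $\sigma(b)\in\cP$. For $c\in\cP$,
\[
\sum_ru_rbcu_r^*=\sum_{r,s}u_sc\,F(\sigma(b)u_s^*u_r)u_r^*=\sum_su_sc\,\sigma(b)u_s^*.
\]
Hence $\tr(bc)=\tr(c\,\sigma(b))=\tr(\sigma^2(b)c)$, so that $\sigma^2=\iota$. But $\sigma$ is conjugation by the density matrix of $\tr$, and is therefore diagonalizable with positive eigenvalues. Thus $\sigma=\iota$.
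\end{proof}

\subsection{The Fourier transform}

For $b\in\cP$, the element $b(1)\in A$ commutes with $B$, so it is a scalar $\varepsilon(b)$. Since $\varepsilon(b)$ is the inner product of $1$ and $b(1)$, we have $\varepsilon(b^*)=\overline{\varepsilon(b)}$. It follows that $be_B=\varepsilon(b)e_B=e_Bb$. Define
\[
\Phi\colon\hP\to\cP,\qquad\Phi(a)=a(e_B).
\]

\begin{Lem}\label{LemFourier}
We have $\varepsilon\circ\Phi=\htr$, and $\sqrt n\,\Phi$ is a unitary from $L^2(\hP,\htr)$ onto $L^2(\cP,\tr)$.
\end{Lem}

\begin{proof}
As $A_1\cong A\otimes_BA$, an $A$-bimodule map on $A_1$ is determined by its value at $e_B$, and this value can be any element commuting with $B$. So $\Phi$ is bijective. With $u_i=\sqrt n\,v_ie_B$, each $a\in\hP$ equals $\sum_ia(u_i)e_Au_i^*$. Hence
\[
\htr(a)=n^{-1}\sum_ia(u_i)u_i^*=\sum_iv_i\Phi(a)e_Bv_i^*=\varepsilon(\Phi(a)).
\]
Consequently, for $a,a'\in\hP$,
\[
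\tr(\Phi(a)^*\Phi(a'))=E_1\bigl(e_B\,\Phi(a^*a')\bigr)=n^{-1}\,\htr(a^*a').\qedhere
\]
\end{proof}

\subsection{Intermediate subalgebras}

Let $C\in\cI$, with conditional expectation $E_C\colon A\to C$. Uniqueness of $E$ gives $E\circ E_C=E$. Therefore $E_C$ is the orthogonal projection of the Hilbert module $A$ onto $C$. As an element of $\cP$ we denote it by $e_C$. It commutes with $C$.

The elements $w_i=E_C(v_i)$ form a quasi-basis for $E|_C$, and $e_C=\sum_iw_ie_Bw_i^*$. So the scalar $[C:B]=\sum_iw_iw_i^*$ equals $n\tr(e_C)$. By Lemma~\ref{LemTrace}(1), the family $([C:B]^{-1/2}v_i)$ is then a quasi-basis for $E_C$. Writing $[A:C]$ for the index of $E_C$, we obtain
\begin{equation}\label{EqIndex}
[A:C][C:B]=n,\qquad\tr(e_C)=[A:C]^{-1}.
\end{equation}

\begin{Lem}\label{LemDual}
The element $f_C=[C:B]^{-1}\Phi^{-1}(e_C)$ of $\hP$ is a projection with $\htr(f_C)=[C:B]^{-1}$. Every element of its range is a right $C$-linear map on $A$.
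\end{Lem}

\begin{proof}
By definition $f_C(xe_By)=[C:B]^{-1}xe_Cy$ for $x,y\in A$, which gives the last assertion. Further,
\[
f_C(e_C)=[C:B]^{-1}\sum_iw_ie_Cw_i^*=e_C,
\]
so $f_C$ is idempotent. For $z\in A$ we have $e_Cze_B=E_C(z)e_B$ and $e_Bze_C=e_BE_C(z)$. Thus $E_1(e_Cze_B)=E_1(e_Bze_C)$, which says that $f_C$ is self-adjoint. The value of the trace follows from Lemma~\ref{LemFourier} and $\varepsilon(e_C)=1$.
\end{proof}

\begin{Not}
We put $\sH=L^2(\hP,\htr)$. For $C\in\cI$ we write
\[
\xi_C=[C:B]^{1/2}f_C\in\sH,\qquad\omega_C(a)=\langle\xi_C,a\xi_C\rangle=[C:B]\,\htr(f_Ca).
\]
\end{Not}

Then $\xi_C$ is a unit vector, and $\omega_C$ is a state on $\hP$ with support $f_C$. For every $k\geq 1$,
\begin{equation}\label{EqDom}
\omega_C^{\otimes k}\leq[C:B]^k\,\htr^{\otimes k}.
\end{equation}
Moreover, by~\eqref{EqIndex},
\begin{equation}\label{EqXi}
\sqrt n\,\Phi(\xi_C)=\tr(e_C)^{-1/2}e_C.
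\end{equation}

\section{Approximate duplication of the Jones projections}\label{SecDup}

We continue with the notation of Section~\ref{SecRel}. In addition, $\tau$ is an arbitrary faithful positive trace on $\cP$. For Theorems~\ref{ThmMain} and~\ref{ThmSum}, only the case $\tau=\tr$ is needed.

\begin{Def}
The \emph{Fourier kernel} is the element $W\in\hP\otimes\cP$ determined by
\[
(\htr\otimes\iota)(W(a\otimes1))=\Phi(a),\qquad a\in\hP.
\]
Equivalently, $W=\sum_ja_j^*\otimes\Phi(a_j)$ for any orthonormal basis $(a_j)$ of $\sH$.
\end{Def}

As an example, let $B=A^G$ for an outer action of a finite group on a factor. Then $\cP$ is the group algebra, $\hP=C(G)$ and $W=\sum_g\delta_g\otimes g$. For $C=A^H$, the state $\omega_C$ is the uniform distribution on $H$. In general $W$ is not unitary, but it keeps the following properties.

\begin{Lem}\label{LemKernel}
Let $C\in\cI$, and write $e=e_C$, $f=f_C$ and $\omega=\omega_C$.
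\begin{thmenum}
\item $(\omega\otimes\iota)(W)=e$.
\item $W(f\otimes e)=f\otimes e=(f\otimes e)W$.
\item $(\omega\otimes\tau)(W^*(1\otimes y)W)\leq\tau(y)$ for all positive $y\in\cP$.
\end{thmenum}
\end{Lem}

\begin{proof}
Part (1) is the identity $[C:B]\Phi(f)=e$.

After slicing the first leg, part (2) becomes
\[
\Phi(fa)e=\htr(fa)e,\qquad e\,\Phi(af)=\htr(af)e,\qquad a\in\hP.
\]
If $b\in\cP$ is either left or right $C$-linear, then $b(c)=\varepsilon(b)c$ for $c\in C$, that is, $be=\varepsilon(b)e$. Now $\Phi(fa)$ is in the range of $f$, hence right $C$-linear. With Lemma~\ref{LemFourier}, this gives the first identity. The element $b=\Phi(af)=[C:B]^{-1}a(e)$ commutes with $C$, because $e$ does and $a$ is an $A$-bimodule map. So $b^*$ is left $C$-linear, and taking adjoints in $b^*e=\varepsilon(b^*)e$ gives the second identity.

For (3), let $(a_j)$ be an orthonormal basis of $f\hP$. Completing it by one of $(1-f)\hP$, we see that $W(f\otimes1)=\sum_ja_j^*\otimes\Phi(a_j)$. Therefore
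\begin{equation}\label{EqSlice}
(\omega\otimes\tau)(W^*(1\otimes y)W)=[C:B]\,\tau\Bigl(y\sum_j\Phi(a_j)\Phi(a_j)^*\Bigr).
\end{equation}
The elements $b_j=\sqrt n\,\Phi(a_j)$ lie in the range of $f$, and $E_1(b_j^*b_l)=\delta_{jl}1$ by Lemma~\ref{LemFourier}. So the $b_je_Ab_j^*$ are mutually orthogonal projections in $A_2$, and $\sum_jb_je_Ab_j^*\leq f$. Applying $E_2$ gives
\[
\sum_j\Phi(a_j)\Phi(a_j)^*\leq\htr(f)1=[C:B]^{-1}1.
\]
Together with~\eqref{EqSlice}, this proves (3).
\end{proof}

Put $T=\frac12(1+W)$. For $1\leq i\leq k$, let $T_i\in\hP^{\otimes k}\otimes\cP$ be the copy of $T$ whose first leg is in the $i$-th factor. We define
\[
Z_k=T_1T_2\cdots T_k\in\hP^{\otimes k}\otimes\cP,\qquad D_k=(\iota\otimes\tau)(Z_k^*Z_k)\in\hP^{\otimes k}.
\]
In the example above, $Z_k(g_1,\ldots,g_k)$ is the distribution of a random subproduct of $g_1\cdots g_k$. By Lemma~\ref{LemKernel}(2),
\begin{equation}\label{EqFix}
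(f_C^{\otimes k}\otimes e_C)Z_k=f_C^{\otimes k}\otimes e_C,\qquad C\in\cI.
\end{equation}
Since $f_B=1$, this gives $Z_k^*Z_k\geq Z_k^*(1\otimes e_B)Z_k=1\otimes e_B$. In particular, $D_k$ is invertible.

\begin{Lem}\label{LemHalf}
For all $C\in\cI$ and $k\geq1$, we have $\omega_C^{\otimes k}(D_k)\leq\tau(e_C)+2^{-k}\tau(1)$.
\end{Lem}

\begin{proof}
Write $e=e_C$ and $\omega=\omega_C$, and consider the positive map
\[
\Psi\colon\cP\to\cP,\qquad\Psi(y)=(\omega\otimes\iota)(T^*(1\otimes y)T).
\]
Put $y_j=\Psi^j(1)$. Slicing the legs of $T_k^*\cdots T_1^*T_1\cdots T_k$ one at a time, starting with the first, we find $\omega^{\otimes k}(D_k)=\tau(y_k)$.

The state $\omega$ is supported on $f_C$, and $T(f_C\otimes e)=f_C\otimes e$. Hence $e\Psi(y)e=eye$, so that $ey_je=e$ for all $j$. For positive $y$, parts (1) and (3) of Lemma~\ref{LemKernel} give
\begin{align*}
\tau(\Psi(y))&=\tfrac14\bigl(\tau(y)+2\tau(ey)+(\omega\otimes\tau)(W^*(1\otimes y)W)\bigr)\\
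&\leq\tfrac12\tau(y)+\tfrac12\tau(ey).
\end{align*}
Thus $\tau(y_{j+1})-\tau(e)\leq\frac12(\tau(y_j)-\tau(e))$, and the lemma follows by induction.
\end{proof}

We identify $\sH^{\otimes k}$ with $L^2(\hP^{\otimes k},\htr^{\otimes k})$. For a Hilbert space $\mathscr{K}$, we call an isometry $\sH^{\otimes k}\to\sH^{\otimes k}\otimes\mathscr{K}$ a \emph{module isometry} if it commutes with right multiplication by $\hP^{\otimes k}$ on the factor $\sH^{\otimes k}$.

\begin{Prop}\label{PropDup}
The formula $U_kx=Z_k(D_k^{-1/2}x\otimes1)$ defines a module isometry $U_k\colon\sH^{\otimes k}\to\sH^{\otimes k}\otimes L^2(\cP,\tau)$. For every $C\in\cI$, the unit vector $\eta_C=\tau(e_C)^{-1/2}e_C$ satisfies
\[
\bigl\|U_k\xi_C^{\otimes k}-\xi_C^{\otimes k}\otimes\eta_C\bigr\|^2\leq2^{-k}\,\frac{\tau(1)}{\tau(e_C)}.
\]
\end{Prop}

\begin{proof}
The map $U_k$ commutes with right multiplications, and
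\[
\|U_kx\|^2=\htr^{\otimes k}(x^*D_k^{-1/2}D_kD_k^{-1/2}x)=\|x\|^2.
\]
Put $s=2^{-k}\tau(1)/\tau(e_C)$. Using in turn~\eqref{EqFix}, Jensen's inequality for the convex function $t\mapsto t^{-1/2}$, and Lemma~\ref{LemHalf}, we obtain
\begin{align*}
\langle\xi_C^{\otimes k}\otimes\eta_C,U_k\xi_C^{\otimes k}\rangle&=\tau(e_C)^{1/2}\,\omega_C^{\otimes k}(D_k^{-1/2})\\
&\geq\tau(e_C)^{1/2}\,\omega_C^{\otimes k}(D_k)^{-1/2}\geq(1+s)^{-1/2}\geq1-\tfrac s2.
\end{align*}
Both vectors have norm one, so their squared distance is at most $s$.
\end{proof}

For $\tau=\tr$, the inverse Fourier transform turns $\eta_C$ into one more copy of $\xi_C$. This new copy can be used in the next step, which makes the errors decrease geometrically.

\begin{Cor}\label{CorDup}
\begin{thmenum}
\item For each $k\geq1$ there is a module isometry $V_k\colon\sH^{\otimes k}\to\sH^{\otimes k}\otimes\sH$ such that
\[
\bigl\|V_k\xi_C^{\otimes k}-\xi_C^{\otimes(k+1)}\bigr\|^2\leq2^{-k}[A:C],\qquad C\in\cI.
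\]
\item For distinct $C,C'\in\cI$,
\[
0\leq\langle\xi_C,\xi_{C'}\rangle=\frac{\tr(e_Ce_{C'})}{\tr(e_C)^{1/2}\tr(e_{C'})^{1/2}}\leq\frac1{\sqrt2}.
\]
\end{thmenum}
\end{Cor}

\begin{proof}
For (1), take $\tau=\tr$ and $V_k=(\iota\otimes(\sqrt n\,\Phi)^{-1})U_k$, and use~\eqref{EqIndex} and~\eqref{EqXi}.

The equality in (2) follows from~\eqref{EqXi}. Call the common value $t$. As $e_C$ and $e_{C'}$ are distinct nonzero projections, $0\leq t<1$. Since $V_k$ preserves inner products, part (1) gives $t^k-t^{k+1}\leq2\sqrt n\,2^{-k/2}$ for all $k$. Taking $k$-th roots and letting $k\to\infty$, we get $t\leq2^{-1/2}$.
\end{proof}

\section{Counting intermediate subalgebras}\label{SecCount}

The next lemma converts duplication into a family of positive elements which tell the states $\omega_C^{\otimes k}$ apart. They replace the events `the $k$-tuple generates $H$' of the group case.

\begin{Lem}\label{LemId}
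Let $S\subseteq\cI$ be finite, and let $V\colon\sH^{\otimes k}\to\sH^{\otimes k}\otimes\mathscr{K}$ be a module isometry. Let $t\geq0$. Suppose that unit vectors $\zeta_C\in\mathscr{K}$ and numbers $0\leq s_C\leq1$ satisfy
\[
\bigl\|V\xi_C^{\otimes k}-\xi_C^{\otimes k}\otimes\zeta_C\bigr\|^2\leq2s_C,\qquad C\in S,
\]
and $|\langle\zeta_C,\zeta_{C'}\rangle|\leq t$ for distinct $C,C'\in S$. Then there are positive elements $p_C\in\hP^{\otimes k}$ with
\[
\sum_{C\in S}p_C\leq(1+t|S|)1,\qquad\omega_C^{\otimes k}(p_C)\geq(1-s_C)^2.
\]
\end{Lem}

\begin{proof}
Write $\zeta_C^*=\langle\zeta_C,\,\cdot\,\rangle$. The operator $(\iota\otimes\zeta_C^*)V$ on $\sH^{\otimes k}$ commutes with right multiplications, so it is left multiplication by some $r_C\in\hP^{\otimes k}$. Put $p_C=r_C^*r_C$. Then
\[
\sum_{C\in S}p_C=V^*\Bigl(1\otimes\sum_{C\in S}\zeta_C\zeta_C^*\Bigr)V.
\]
The operator $\sum_C\zeta_C\zeta_C^*$ has the same norm as the Gram matrix of the $\zeta_C$, which is at most $1+t|S|$. Further,
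\[
\operatorname{Re}\omega_C^{\otimes k}(r_C)=\operatorname{Re}\langle\xi_C^{\otimes k}\otimes\zeta_C,V\xi_C^{\otimes k}\rangle\geq1-s_C,
\]
and the Cauchy--Schwarz inequality gives the second assertion.
\end{proof}

\begin{Theorem}[Theorem~\ref{ThmSum}]
For every $k\geq1$,
\begin{equation}\label{EqSum}
\sum_{C\in\cI}[C:B]^{-k}\bigl(1-6\cdot2^{-k}[A:C]\bigr)_+^2\leq1.
\end{equation}
\end{Theorem}

\begin{proof}
Put $s_C=6\cdot2^{-k}[A:C]$, and let $S$ be any finite set of $C\in\cI$ with $s_C\leq1$. For $L\geq1$, the composition
\[
V=V_{k+L-1}\cdots V_{k+1}V_k\colon\sH^{\otimes k}\to\sH^{\otimes k}\otimes\sH^{\otimes L}
\]
is a module isometry. By Corollary~\ref{CorDup}(1) and the triangle inequality,
\[
\bigl\|V\xi_C^{\otimes k}-\xi_C^{\otimes(k+L)}\bigr\|\leq\sum_{j\geq k}\bigl(2^{-j}[A:C]\bigr)^{1/2}=(2+\sqrt2)\bigl(2^{-k}[A:C]\bigr)^{1/2}.
\]
As $(2+\sqrt2)^2<12$, the square of this is at most $2s_C$. By Corollary~\ref{CorDup}(2), Lemma~\ref{LemId} applies with $\zeta_C=\xi_C^{\otimes L}$ and $t=2^{-L/2}$. With~\eqref{EqDom} we obtain
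\[
\sum_{C\in S}[C:B]^{-k}(1-s_C)^2\leq\sum_{C\in S}\htr^{\otimes k}(p_C)\leq1+2^{-L/2}|S|.
\]
Let $L\to\infty$, and take the supremum over $S$.
\end{proof}

\begin{Cor}\label{CorLayer}
For real $a,m\geq1$, at most $16\,a^{\lceil\log_2m\rceil+3}$ subalgebras $C\in\cI$ satisfy $[C:B]\leq a$ and $[A:C]\leq m$.
\end{Cor}

\begin{proof}
For $k=\lceil\log_2m\rceil+3$, each of them contributes at least $a^{-k}(1-\frac68)^2=a^{-k}/16$ to~\eqref{EqSum}.
\end{proof}

\begin{Theorem}[Theorem~\ref{ThmMain}]
We have $|\cI|\leq2^{10}n^{\frac14\log_2n+2}$.
\end{Theorem}

\begin{proof}
Put $x=\frac12\log_2n+2$. Partition $\cI$ into the sets
\[
\cI_k=\{C\in\cI\mid2^{k-4}<[A:C]\leq2^{k-3}\},\qquad k\geq3.
\]
For $C\in\cI_k$, equation~\eqref{EqIndex} gives $[C:B]<2^{4-k}n=2^{2x-k}$. By Corollary~\ref{CorLayer},
\[
|\cI_k|\leq16\cdot2^{k(2x-k)}=16\cdot2^{x^2}\,2^{-(k-x)^2}.
\]
It remains to note that $\sum_{k\in\mathbb{Z}}2^{-(k-x)^2}\leq2\sum_{j\geq0}2^{-j^2}<4$ and $2^{x^2}=16\,n^{\frac14\log_2n+2}$.
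\end{proof}

To remove the index from the estimate, we apply Proposition~\ref{PropDup} with a different trace. We have not tried to optimize the constants here.

\begin{Theorem}[Theorem~\ref{ThmDim}]
With $d=\dim\cP$, we have $|\cI|\leq8\,d^{\,5\log_2d+18}$.
\end{Theorem}

\begin{proof}
Let $\tau$ and $\widehat\tau$ be the traces on $\cP$ and $\hP$ which take the value $1$ on minimal projections. Both algebras have dimension $d$, so $\tau(1)\leq d$ and $\widehat\tau(1)\leq d$. Fix $r\in\{1,\ldots,d\}$, and let $S$ be the finite set of $C\in\cI$ with $\tau(e_C)=r$.

Take distinct $C,C'\in S$, labelled so that $\tr(e_C)\geq\tr(e_{C'})$. By Corollary~\ref{CorDup}(2), the positive element $y=e_C(1-e_{C'})e_C$ satisfies $\tr(y)\geq(1-2^{-1/2})\tr(e_C)\geq\frac14\tr(e_C)$. Hence $\tau(y)\geq\|y\|\geq\frac14$, and
\begin{equation}\label{EqSep}
0\leq\langle\eta_C,\eta_{C'}\rangle=1-\frac{\tau(y)}{r}\leq1-\frac1{4d}.
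\end{equation}

Put $l=\lceil\log_2d\rceil$, $k=5l+12$ and $L=2^{2l+6}$. Applying $U_k$ to the factor $\sH^{\otimes k}$ a total of $L$ times gives a module isometry $V\colon\sH^{\otimes k}\to\sH^{\otimes k}\otimes L^2(\cP,\tau)^{\otimes L}$ with
\[
\bigl\|V\xi_C^{\otimes k}-\xi_C^{\otimes k}\otimes\eta_C^{\otimes L}\bigr\|^2\leq L^22^{-k}d\leq1,\qquad C\in S.
\]
We have $L/(4d)\geq2^{l+4}\geq kl+3$. So by~\eqref{EqSep}, the inner products between distinct $\eta_C^{\otimes L}$ are at most $2^{-kl-3}\leq(8d^k)^{-1}$. Apply Lemma~\ref{LemId} with $s_C=\frac12$. Every state on $\hP^{\otimes k}$ is dominated by $\widehat\tau^{\otimes k}$, so
\[
\frac{|S|}4\leq\sum_{C\in S}\widehat\tau^{\otimes k}(p_C)\leq d^k\Bigl(1+\frac{|S|}{8d^k}\Bigr).
\]
Thus $|S|\leq8d^k$. Summing over $r$ gives $|\cI|\leq8d^{k+1}$, and $k+1\leq5\log_2d+18$.
\end{proof}

\section{Actions of compact quantum groups}\label{SecQG}

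Let a compact quantum group $\G$ act freely on a unital C$^*$-algebra $A$, and let $\pi$ be an irreducible representation on $\sH_\pi$, of quantum dimension $\delta$. By~\cite[Theorem 1.3]{DY}, the Wassermann-type inclusion
\begin{equation}\label{EqWas}
A^{\G}\subseteq(A\otimes B(\sH_\pi))^{\G}
\end{equation}
has a conditional expectation of finite index $\delta^2$.

\begin{Cor}
If $(A^{\G})'\cap A=\mathbb{C}1$, then at most $2^{10}\delta^{\log_2\delta+4}$ intermediate C$^*$-algebras of~\eqref{EqWas} admit a conditional expectation.
\end{Cor}

\begin{proof}
The relative commutant of~\eqref{EqWas} consists of the invariant elements of $1\otimes B(\sH_\pi)$, which are scalars. So Theorem~\ref{ThmMain} applies with $n=\delta^2$.
\end{proof}

For statements about $\G$ alone, it is convenient to use tensor categories. A \emph{connected Q-system} in a rigid C$^*$-tensor category with simple unit $\mathbf{1}$ is a C$^*$-Frobenius algebra $Q$ with $\dim\operatorname{Hom}(\mathbf{1},Q)=1$. A \emph{subsystem} is a subobject containing the unit which is a Q-system for the restricted product. We use three known results.

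\begin{enumerate}[label=(\alph*)]
\item A countably generated rigid C$^*$-tensor category with simple unit is equivalent to a full subcategory of the finite index bimodules over a II$_1$ factor $N$~\cite{BHP}.
\item A connected Q-system $Q$ of such bimodules is of the form $L^2(M)$ for an irreducible subfactor $N\subseteq M$, whose index is the intrinsic dimension $\dim Q$. The subsystems $Q_0$ correspond bijectively to the intermediate subfactors $P$, with $[P:N]=\dim Q_0$~\cite{Lon1,Bis,JP}.
\item A finite dimensional C$^*$-algebra with an ergodic action of $\G$, given the inner product of its invariant state, is a connected Q-system in the representation category of $\G$~\cite{AD,NY}.
\end{enumerate}

\begin{Prop}\label{PropQ}
Let $Q$ be a connected Q-system. Then Theorems~\ref{ThmMain}, \ref{ThmSum} and~\ref{ThmDim} and Corollary~\ref{CorLayer} hold for the set of its subsystems. Here $n=\dim Q$ and $d=\dim\End(Q)$, and the indices $[C:B]$ and $[A:C]$ of a subsystem $Q_0$ are $\dim Q_0$ and $n/\dim Q_0$.
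\end{Prop}

\begin{proof}
Apply (a) to the subcategory generated by $Q$, and then (b). Since the subcategory is full, $N'\cap M_1\cong\End(Q)$.
\end{proof}

\begin{Theorem}[Theorem~\ref{ThmQG}, first part]
Let $\G$ act ergodically on a finite dimensional C$^*$-algebra $D$ of quantum dimension $n$. Then $D$ has at most $2^{10}n^{\frac14\log_2n+2}$ invariant unital $^*$-subalgebras.
\end{Theorem}

\begin{proof}
The action on such a subalgebra is again ergodic, and its invariant state is the restriction of that of $D$. By (c), it is a subsystem of the connected Q-system $D$. The intrinsic dimension of a representation is its quantum dimension, so Proposition~\ref{PropQ} applies.
\end{proof}

\begin{Theorem}[Theorem~\ref{ThmQG}, second part]
A Hopf C$^*$-algebra $(H,\Delta)$ of finite dimension $n$ has at most $2^{10}n^{\frac14\log_2n+2}$ right coideal $^*$-subalgebras, and at most $16\,n^{\log_2n+4}$ Hopf $^*$-automorphisms.
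\end{Theorem}

\begin{proof}
The coproduct is an ergodic action on $H$, whose invariant unital $^*$-subalgebras are the right coideal $^*$-subalgebras. Finite quantum groups are of Kac type, so quantum dimensions are ordinary dimensions. This gives the first bound.

For the second, let $H^{\mathrm{cop}}$ be $H$ with the opposite coproduct. For a Hopf $^*$-automorphism $\gamma$, put
\[
H_\gamma=(\iota\otimes\gamma)\Delta(H)\subseteq H^{\mathrm{cop}}\otimes H.
\]
In Sweedler notation, the coproduct of $H^{\mathrm{cop}}\otimes H$ sends $x_{(1)}\otimes\gamma(x_{(2)})$ to
\[
\bigl(x_{(2)}\otimes\gamma(x_{(3)})\bigr)\otimes\bigl(x_{(1)}\otimes\gamma(x_{(4)})\bigr).
\]
So $H_\gamma$ is a right coideal $^*$-subalgebra of dimension $n$ in a Hopf C$^*$-algebra of dimension $n^2$. It determines $\gamma$: if $\epsilon$ is the counit, the pairs $((\iota\otimes\epsilon)z,(\epsilon\otimes\iota)z)$ with $z\in H_\gamma$ form the graph of $\gamma$. Proposition~\ref{PropQ} and Corollary~\ref{CorLayer}, with $a=m=n$, now give the bound.
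\end{proof}

\begin{Rem}
Both leading exponents are optimal. For $n=2^r$, the algebra of functions on $(\mathbb{Z}/2)^r$ has at least $2^{\lfloor r^2/4\rfloor}$ coideal $^*$-subalgebras. Its automorphism group $GL_r(\mathbb{F}_2)$ has more than $\frac14n^{\log_2n}$ elements.
\end{Rem}

\end{document}
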